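# On the almost sure well-posedness of the wave map problem in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Cauchy problem for wave maps from $\mathbb R\times\mathbb T^n$ into any closed Riemannian manifold is almost surely locally well posed for data built from a stationary Gaussian field of any regularity $s>1/2$. The threshold does not depend on $n$. For $n\ge2$ it lies below both the critical exponent $n/2$ and the energy space. In odd dimensions $n\ge3$, small random data on a hyperboloid give global solutions with high probability. The proof combines concentration of measure with a gauge theoretic stability estimate for solutions bounded in $C^r$, $r>1/2$.

## 0. Introduction

The well-posedness theory for wave maps on $\mathbb R\times\mathbb R^n$ has been carried down to the scale invariant space $\dot H^{n/2}$. Klainerman–Machedon [13] and Klainerman–Selberg [15] treated the exponents above $n/2$. Small critical data were treated by Tao [23] for spheres, by Klainerman–Rodnianski [14] for $n\ge5$, by Shatah–Struwe [22] and Nahmod–Stefanov–Uhlenbeck [20] for $n\ge4$, and by Tataru [25] for $n\ge2$. The deterministic theory ends there. For example, rescaled copies of Shatah's self-similar solution [21] have arbitrarily small supercritical norm and break down in arbitrarily short time.

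The exponent $n/2$ reflects the possibility of focusing, and focusing requires coherent phases. One therefore expects typical data to behave much better. Such results for power nonlinearities go back to Bourgain [1] and Burq–Tzvetkov [7]; see also Deng–Nahmod–Yue [10]. Derivative nonlinearities are harder, because the solution is not a smoother perturbation of a free wave. Chanillo–Czubak–Mendelson–Nahmod–Staffilani [8] bounded the Picard iterates of some model equations. Bringmann [2] went slightly below the deterministic threshold for a derivative wave equation. Krieger–Lührmann–Staffilani [16] went slightly below scaling for the Maxwell–Klein–Gordon system. For wave maps with $n=1$, data of Brownian regularity are treated in [3], [4], [5], and the deterministic theory covers $s>1/2$ [19]. We know of no almost sure well-posedness theorem for wave maps below the critical exponent when $n\ge2$.

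We prove such a theorem for every $n$, every closed target and every $s>1/2$. No smallness or symmetry is assumed. The gain over the deterministic theory is $(n-1)/2$ derivatives.

The method has two parts. The first is deterministic: as long as solutions stay bounded in $C^r$ with $r>1/2$, their differences and derivatives obey linear $L^2$ estimates. As in [20], we write the equation in terms of a connection $a$, a differentiated field $b$ and a potential for $b$. The gauge is a variant of Tao's microlocal and caloric gauges [23], [24].

The second part recovers the $C^r$ bound. The $L^2$ estimate makes each point value of the solution a Lipschitz function of the high frequency Gaussian coefficients. The loss in Bernstein's inequality is exactly offset by the small size of each coefficient. So the point value concentrates, and translation invariance shows that it concentrates near zero. No expansion in Wiener chaos is needed. Concentration gives probabilistic Sobolev embeddings for linear problems in Burq–Lebeau [6]. Bounding fluctuations by sensitivities, and means by stationarity, is familiar from [12] and [18]. Adding the data one frequency block at a time follows [2] and [10].

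We note the limits of the result. The Fourier coefficients of the field must obey a pointwise bound, so we do not treat the randomization of an arbitrary $H^s$ function. Solutions are defined as unique limits of smooth ones. Stationarity matters to the argument; for blow-up produced by co-rotational noise see [11].

Section 1 formulates the problem and states the results. Section 2 contains the product estimates, and Section 3 constructs the gauge. Section 4 proves the stability estimate. Section 5 contains the probabilistic argument. In Section 6 we construct the map.

## 1. Formulation of the problem

Let $\mathbb T^n=(\mathbb R/2\pi\mathbb Z)^n$, $n\ge1$. Greek indices run from $0$ to $n$, with $\partial_0=\partial_t$ and $v^\alpha w_\alpha=v_0w_0-\sum_{i\ge1}v_iw_i$. We write $\nabla$ for the spatial gradient and $\partial$ for the full one. Let $\Gamma(z)$, $z\in\mathbb R^L$, be a smooth family of symmetric bilinear maps $\mathbb R^L\times\mathbb R^L\to\mathbb R^L$. This is a torsion free connection on $\mathbb R^L$. We study

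$$\Box u+\Gamma(u)(\partial^\alpha u,\partial_\alpha u)=0,\qquad \Box=\partial_t^2-\Delta. \tag{1.1}$$

If $M\subset\mathbb R^L$ is a closed Riemannian manifold, let $-\Gamma$ extend its second fundamental form. Smooth solutions of (1.1) with data in $TM$ are then exactly the wave maps into $M$.

We use the classical theory of (1.1) freely [26]. Smooth data have a unique maximal smooth solution, which depends smoothly on the data and continues as long as it is bounded in $C^1$.

Let $P_k$, $k\ge0$, be Littlewood–Paley projections in $x$. The symbol of $P_k$ is supported in $2^{k-1}\le|\ell|\le2^{k+1}$, or in $|\ell|\le2$ if $k=0$. Write $f_k=P_kf$ and $f_{\le k}=\sum_{i\le k}f_i$, and put

$$\|f\|_{C^\gamma}=\sup_k2^{\gamma k}\|f_k\|_{L^\infty},\qquad \|f\|_{B^\gamma}=\sup_k2^{\gamma k}\|f_k\|_{L^2}.$$

For $u[t]=(u(t),\partial_tu(t))$, let $\|u[t]\|_{C^r}=\|u(t)\|_{C^r}+\|\partial_tu(t)\|_{C^{r-1}}$, and define $\|u[t]\|_{B^r}$ likewise.

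The random field is the $\mathbb R^d\times\mathbb R^d$-valued series

$$\phi=(\phi^{\rm p},\phi^{\rm v})=\sum_{\ell\in\mathbb Z^n}\langle\ell\rangle^{-s-n/2}\,C_\ell\,\xi_\ell\,e^{i\ell\cdot x}. \tag{1.2}$$

The $\xi_\ell\in\mathbb C^{2d}$ are standard Gaussian vectors, independent except that $\xi_{-\ell}=\bar\xi_\ell$. The $C_\ell$ are matrices of norm at most $1$ with $C_{-\ell}=\bar C_\ell$. If $C_\ell=I$, then almost surely $\phi$ belongs to $C^\gamma$ for every $\gamma<s$ and does not belong to $H^s$. The data are

$$u(0,x)=\Psi(x,\phi^{\rm p}),\qquad \partial_tu(0,x)=\Xi(x,\phi^{\rm p})\langle D\rangle\phi^{\rm v}+\Xi_0(x,\phi^{\rm p}), \tag{1.3}$$

where $\Psi,\Xi,\Xi_0$ are arbitrary smooth functions.

For example, let $(\bar u_0,\bar u_1)$ be smooth data in $TM$. Take $u(0)$ to be $\exp_{\bar u_0}$ of the tangential part of $\phi^{\rm p}$. Take $\partial_tu(0)$ to be the tangential part, at $u(0)$, of $\bar u_1+\langle D\rangle\phi^{\rm v}$. By finite speed of propagation, (1.3) also covers compactly supported random perturbations on $\mathbb R^n$ over bounded time intervals.

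Let $\phi^{\le J}$ be the part of (1.2) with $|\ell|<2^J$. Let $u^J$ be the maximal smooth solution with $\phi$ replaced by $\phi^{\le J}$ in (1.3).

**(1.4) Theorem.** *Let $n\ge1$ and $\frac12<r<\min(s,1)$.*

*(i) Almost surely there is $T>0$ such that $u^J$ exists on $[0,T]$ for all large $J$, and $u^J[t]$ converges in $C^r$, uniformly on $[0,T]$, to a limit $u[t]$.*

*(ii) Suppose that the solution $\bar u$ with $\phi=0$ exists on a given interval $[0,T]$, and replace $\phi$ by $\varepsilon\phi$. There is $c>0$ such that, for all small $\varepsilon$, with probability at least $1-\exp(-\varepsilon^{-c})$, the conclusion of (i) holds on this interval and $\sup_t\|u[t]-\bar u[t]\|_{C^r}\le\varepsilon^c$.*

*(iii) The limit is unique in the following sense. Let a sequence of smooth solutions be bounded in $C^r$ on $[0,T]$, with data converging to $u[0]$ in $B^r$. Then it converges to $u$ in $B^r$, uniformly on $[0,T]$.*

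For the global statement, let $n\ge3$ be odd and $\beta=(n-1)/2$. In the cone $t>|x|$ of Minkowski space put
$$\Omega=(t^2-|x|^2)^{-1},\qquad (X_0,X)=\Omega\,(t,x).$$
The disc $X_0=1$, $|X|<1$ is the hyperboloid $\mathcal H=\{t^2-|x|^2=t,\ t\ge1\}$. Use coordinates centered at any point of a $d$-dimensional Riemannian manifold, and write $u=\Omega^\beta\tilde u$.

**(1.5) Corollary.** *Let $s>1/2$, and prescribe $(\tilde u,\partial_{X_0}\tilde u)=\varepsilon(\phi^{\rm p},\langle D\rangle\phi^{\rm v})$ on $\mathcal H$. For small $\varepsilon$, with probability at least $1-\exp(-\varepsilon^{-c})$, the wave maps with truncated data exist in the whole future of $\mathcal H$ for all large $J$. They converge uniformly there, and the limit satisfies $|u|\le C\varepsilon^c(t^2-|x|^2)^{-(n-1)/2}$.*

The deterministic input has the following consequence.

**(1.6) Theorem.** *Let $\frac12<r<1$. If $u,v$ are smooth solutions of (1.1) with $\|u[t]\|_{C^r},\|v[t]\|_{C^r}\le R$ on $[0,T]$, then*
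$$\|u[t]-v[t]\|_{B^r}\le C(R,T)\,\|u[0]-v[0]\|_{B^r}.$$
*A smooth solution cannot break down while $\|u[t]\|_{C^r}$ stays bounded.*

**Remark.** For the class (1.1), the exponent $1/2$ in Theorem (1.4) is optimal. Let $v^0,v^1,v^2$ be free waves and let
$$\Box v^3=v^1\partial^\alpha v^0\partial_\alpha v^2-v^2\partial^\alpha v^0\partial_\alpha v^1.$$
Take $\partial_tv^0=1$, $v^1=\varphi$ and $\partial_tv^2=\langle D\rangle\varphi$ at $t=0$, where $\varphi=\sum_{|\ell|<2^J}\langle\ell\rangle^{-s-n/2}\xi_\ell e^{i\ell\cdot x}$ is scalar. Let the other data vanish. Then $\int v^3dx$ is a constant multiple of $t^2\sum_{|\ell|<2^J}\langle\ell\rangle^{1-2s-n}|\xi_\ell|^2$. This diverges almost surely if $s\le1/2$. We do not claim optimality for each individual Riemannian target.

## 2. Definitions and product estimates

We estimate differences and parameter derivatives at the same time. Let $Y$ be $\{0,1\}$ or $\mathbb T^n$. For a function $f(x,y)$ on $\mathbb T^n\times Y$ put, respectively,

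$$[f]=\|f(\cdot,1)-f(\cdot,0)\|_{L^2_x}\qquad\text{or}\qquad [f]=\|\nabla_y^Nf\|_{L^2_{x,y}},$$

where $N\ge1$ is fixed. In both cases, for smooth $F$,

$$[fh]\lesssim\|f\|_\infty[h]+[f]\,\|h\|_\infty,\qquad [F(f)]\le C(F,\|f\|_\infty)\,[f]. \tag{2.1}$$

In the second case these are Moser's inequalities in $y$ [26], integrated in $x$. Put $[f]_\gamma=\sup_k2^{\gamma k}[f_k]$. The $C^\gamma$ norm of a family includes the supremum over $y$.

Given a number $\mathcal N>0$, define

$$\|f\|=\|f\|_{L^\infty_{x,y}}+\mathcal N^{-1}[f],\qquad \|f\|_\gamma=\sup_k2^{\gamma k}\|f_k\|.$$

In Sections 2–4, the notation $f=O(A)$ means $\|f\|\lesssim A$, and $f\in\mathcal C^\gamma$ means $\|f\|_\gamma\lesssim1$. *No implicit constant depends on $\mathcal N$.*

By (2.1), $\|fh\|\lesssim\|f\|\|h\|$, and $F(f)=O(1)$ whenever $f=O(1)$. The norm is invariant under translations in $x$. Hence convolution with an $L^1_x$ kernel is bounded, and the usual Littlewood–Paley calculus applies.

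**(2.2) Lemma.** *Let $\frac12<r'<r<1$.*

*(a) Let $0<\gamma<1$. If $f^\kappa=O(2^{-\gamma\kappa})$ and $\nabla f^\kappa=O(2^{(1-\gamma)\kappa})$ for $\kappa\ge0$, then $\int f^\kappa d\kappa\in\mathcal C^\gamma$. The same holds for sums. Smooth functions of elements of $\mathcal C^\gamma$ belong to $\mathcal C^\gamma$.*

*(b) If $f\in\mathcal C^{1/2}$ and $h\in\mathcal C^{r-1}$, then $fh\in\mathcal C^{r-1}$. Moreover*
$$[fh]_{r-1}\lesssim\|f\|_{C^r}[h]_{r-1}+[f]_{r'}\|h\|_{C^{r-1}}.$$

*(c) Let $f\in\mathcal C^r$ and $h\in\mathcal C^{r-1}$. Let $\tilde P_j$ be $P_j$, or a multiplier $m(2^{-j}D)$ with $m$ smooth and supported in $\frac12\le|\ell|\le2$. Then*
$$\tilde P_j(fh)=f\,\tilde P_jh+O(2^{(1-2r)j}).$$

*Proof.* (a) For $k\ge1$, $P_kf^\kappa=O(\min(2^{-\gamma\kappa},2^{(1-\gamma)\kappa-k}))$. Integrate in $\kappa$. For compositions, apply this to the terms $F(f_{\le k})-F(f_{\le k-1})$.

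(b) The term $P_k(f_ih_l)$ vanishes unless $\max(i,l)\le k+5$, or $|i-l|\le3$ and $l>k$. Since $1-r<1/2$, the sum of $2^{-i/2}2^{(1-r)l}$ over these pairs is $\lesssim2^{(1-r)k}$. The same sum, together with (2.1), gives the second claim.

(c) Only frequencies of $h$ comparable to $2^j$ contribute to the commutator with $f_{\le j-3}$. That commutator is therefore $O(2^{-j}\|\nabla f_{\le j-3}\|\,2^{(1-r)j})=O(2^{(1-2r)j})$. For $i>j-3$, both $\tilde P_j(f_ih)=\tilde P_j(f_ih_{\le i+5})$ and $f_i\tilde P_jh$ are $O(2^{(1-2r)i})$. Sum over $i$. ∎

## 3. The gauge and the regularity of the connection 1-form

In this section and the next, $\frac12<r'<r<1$, and $u(t,x,y)$ is a smooth family of solutions of (1.1) on $[0,T]$ with $\|u[t]\|_{C^r}\le R$. At time $t$ we use

$$\mathcal N=\mathcal N(t)=\eta+[u(t)]_r+[\partial_tu(t)]_{r-1},$$

where $\eta>0$ will tend to zero at the end. Thus $u\in\mathcal C^r$ and $\partial u\in\mathcal C^{r-1}$. Constants depend only on $\Gamma,n,r,r',N,R,T$.

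For $j\ge11$ and $j-1\le\kappa\le j$, put $\Lambda=2^\kappa$ and
$$S_\kappa=P_{\le j-1}+(\kappa-j+1)P_j,\qquad u^\kappa=S_\kappa u.$$
Then $\partial_\kappa u^\kappa=u_j$. We choose a frame by parallel transport along the curves $\kappa\mapsto u^\kappa(t,x,y)$:

$$\partial_\kappa g^\kappa+\Gamma(u^\kappa)(\partial_\kappa u^\kappa,g^\kappa)=0,\qquad g^{10}=I.$$

Here $\Gamma$ acts on each column of the matrix $g^\kappa$. In this frame define

$$\psi^\kappa=(g^\kappa)^{-1}\partial_\kappa u^\kappa,\qquad b^\kappa_\alpha=(g^\kappa)^{-1}\partial_\alpha u^\kappa,\qquad a^\kappa_\alpha=(g^\kappa)^{-1}\big(\partial_\alpha g^\kappa+\Gamma(u^\kappa)(\partial_\alpha u^\kappa,g^\kappa)\big).$$

Let $\mathcal R^\kappa$ be the curvature tensor at $u^\kappa$, written in the frame. It is a smooth function of $u^\kappa$, $g^\kappa$ and $(g^\kappa)^{-1}$. The absence of torsion and the definition of curvature give

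$$\partial_\kappa b^\kappa_\alpha=\partial_\alpha\psi^\kappa+a^\kappa_\alpha\psi^\kappa,\qquad \partial_\kappa a_\alpha^\kappa=\mathcal R^\kappa(\psi^\kappa,b^\kappa_\alpha). \tag{3.1}$$

Since $u$ is smooth, $g^\kappa,a^\kappa,b^\kappa,\mathcal R^\kappa$ converge smoothly as $\kappa\to\infty$. Call the limits $g,a,b,\mathcal R$, and put

$$\Phi=\int_{10}^\infty\psi^\kappa\,d\kappa,\qquad c_\alpha=b_\alpha^{10}+\int_{10}^\infty a^\kappa_\alpha\psi^\kappa\,d\kappa,\qquad \vec c=(c_1,\dots,c_n).$$

By (3.1) and (1.1),

$$\partial_\alpha u=g\,b_\alpha,\qquad b_\alpha=\partial_\alpha\Phi+c_\alpha,\qquad \partial^\alpha b_\alpha+a^\alpha b_\alpha=0. \tag{3.2}$$

**(3.3) Lemma.** *We have $a=O(1)$ and*
$$g,\ g^{-1},\ \mathcal R,\ \Phi,\ c\in\mathcal C^r,\qquad b,\ \partial\Phi,\ \partial\mathcal R\in\mathcal C^{r-1}.$$
*Moreover $[g]_{r'}+[\vec c\,]_{r'}\lesssim[u]_{r'}$.*

*Proof.* For every $\nu\ge0$,
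$$\nabla^\nu\partial_\kappa u^\kappa=O(\Lambda^{\nu-r}),\qquad \nabla^\nu\partial_\alpha u^\kappa=O(\Lambda^{\nu+1-r}).$$
The matrices $g^\kappa$ and $(g^\kappa)^{-1}$ solve linear equations in $\kappa$ with coefficients $O(\Lambda^{-r})$. By Gronwall's inequality they are $O(1)$. They differ from their limits by $O(\Lambda^{-r})$, and so does $\mathcal R^\kappa$.

Differentiate these equations in $x$ and use induction on $\nu\ge1$. The $\nu$-th derivatives of $g^\kappa$, $(g^\kappa)^{-1}$ and $\mathcal R^\kappa$ are $O(\Lambda^{\nu-r})$. Hence, for all $\nu\ge0$,

$$\nabla^\nu\psi^\kappa=O(\Lambda^{\nu-r}),\qquad \nabla^\nu b^\kappa=O(\Lambda^{\nu+1-r}),\qquad \nabla^\nu\partial_\kappa a^\kappa=O(\Lambda^{\nu+1-2r}). \tag{3.4}$$

Because $r>1/2$, integration gives $a^\kappa=O(1)$ and $\nabla a^\kappa=O(\Lambda^{2-2r})$. Therefore
$$a^\kappa\psi^\kappa=O(\Lambda^{-r}),\qquad \nabla(a^\kappa\psi^\kappa)=O(\Lambda^{2-3r}+\Lambda^{1-r})=O(\Lambda^{1-r}).$$
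Lemma (2.2)(a) now gives the $\mathcal C^r$ bounds. Lemma (2.2)(b) gives the $\mathcal C^{r-1}$ bounds, by (3.2) and the identity $\partial_\alpha g=ga_\alpha-\Gamma(u)(\partial_\alpha u,g)$.

The estimates for $g$ and $\vec c$ did not involve $\partial_tu$. Repeat them with $r'$ in place of $r$ and $\eta+[u]_{r'}$ in place of $\mathcal N$, and let $\eta\to0$. This gives the last claim. ∎

The connection itself has only $2r-1$ derivatives. For $r\le2/3$ this is too few to multiply it by $b$. We therefore identify its rough part.

**(3.5) Proposition.** *We have $a=a^\sharp+a^\flat$, where $a^\flat\in\mathcal C^{1/2}$ and*
$$a^\sharp_\alpha=\sum_{j\ge11}\mathcal R_{\le j-10}\Big(\Phi_j,\ \partial_\alpha\Phi_{\le j-1}+\tfrac12\partial_\alpha\Phi_j\Big).$$

*Proof.* By (3.2), $\partial u=g\,\partial\Phi+gc$, and $gc\in\mathcal C^r$. Lemma (2.2)(c) gives
$$\tilde P_j\partial u=g\,\tilde P_j\partial\Phi+O(2^{(1-2r)j}).$$
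Take $\tilde P_j=P_j$ and sum, to get $S_\kappa\partial u=gS_\kappa\partial\Phi+O(1)$. Next write $P_j=2^{-j}\tilde P_j\cdot\nabla$, to get $u_j=g\Phi_j+O(2^{-2rj})$. Since $(g^\kappa)^{-1}=g^{-1}+O(\Lambda^{-r})$, it follows that for $j-1<\kappa<j$
$$\psi^\kappa=\Phi_j+O(\Lambda^{-2r}),\qquad b^\kappa=S_\kappa\partial\Phi+O(1).$$
Also $\mathcal R^\kappa=\mathcal R_{\le j-10}+O(\Lambda^{-r})$. Thus
$$e^\kappa:=\partial_\kappa a^\kappa-\mathcal R_{\le j-10}(\Phi_j,S_\kappa\partial\Phi)=O(\Lambda^{1-3r}+\Lambda^{-r})=O(\Lambda^{-r}).$$
By (3.4), $\nabla^\nu e^\kappa=O(\Lambda^\nu)$ for every $\nu$.

Integration in $\kappa$ gives the stated formula, with $a^\flat=a^{10}+\int e^\kappa d\kappa$. Choose $\mu>0$ with $r(1-\mu)>1/2$. To bound $P_ke^\kappa$, use $O(\Lambda^{-r})$ when $\kappa\ge(1-\mu)k$. For smaller $\kappa$ use $O((2^{-k}\Lambda)^\nu)$ with $\nu>1/\mu$. This gives $P_ka^\flat=O(2^{-k/2})$. ∎

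## 4. The gauged system

By (3.2) and Proposition (3.5),

$$\partial_tb_0-\Delta\Phi=\big(\operatorname{div}\vec c-a^\alpha c_\alpha-a^{\flat\,\alpha}\partial_\alpha\Phi\big)-a^{\sharp\,\alpha}\partial_\alpha\Phi. \tag{4.1}$$

The bracket belongs to $\mathcal C^{r-1}$, by Lemmas (2.2)(b) and (3.3). The last term is handled by a normal form, which uses the equation itself.

**(4.2) Proposition.** *For every $\epsilon\in(0,\frac12)$ there are smooth functions $p,q$ such that, at each time in $[0,T]$,*
$$\partial_t(b_0-p)=\Delta\Phi+q,\qquad \|p\|_r\le\epsilon,\qquad \|q\|_{r-1}\le C_\epsilon.$$

*Proof.* Call a smooth pair $(p,q)$ admissible if it satisfies the equation and $\|p\|_r\le\epsilon$. Put $Z(t)=\|q(t)\|_{r-1}$. The pair $(0,\partial_tb_0-\Delta\Phi)$ is admissible, and its $Z$ is bounded on $[0,T]$ because everything is smooth. From any admissible pair we construct another one with
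$$Z_{\rm new}\le C_\epsilon+Z/2.$$
Finitely many repetitions then prove the proposition.

*Step 1: frequency decomposition.* Fix a large integer $k_1$. The part of $a^\sharp$ with $j\le k_1$ has $\mathcal C^{1/2}$ norm at most $C(k_1)$, so we add its contribution to the bracket in (4.1). The rest of $a^{\sharp\,\alpha}\partial_\alpha\Phi$ is a sum, with bounded coefficients, of terms
$$\mathcal R_{\le j-10}(\Phi_j,\partial^\alpha\Phi_i)\,\partial_\alpha\Phi_l,\qquad i\le j,\quad j>k_1.$$
Each is $O(2^{-rj}2^{(1-r)(i+l)})$. Apply $P_k$, and let $m=\min(i,l)$ and $h=\max(i,l)$.

The terms with $\max(j,l)\le k+10$ sum to $O(2^{(1-r)k})$. The other terms vanish unless $|h-j|\le5$. Among these, the ones with $m\le k$ again sum to $O(2^{(1-r)k})$. It remains to treat
$$|h-j|\le5,\qquad k<m\le j+5,\qquad j>k_1.$$

*Step 2: the normal form.* Each remaining term is a finite sum of scalar expressions $\rho_{\le j-10}\,f\,\partial^\alpha f'\,\partial_\alpha f''$. Here $\rho$ is a component of $\mathcal R$, and $f,f',f''$ are components of $\Phi_j,\Phi_h,\Phi_m$. Put
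$$\omega=2^{(1-2r)(j+m)},\qquad \omega'=2^{(1-2r)j}2^{-rm}\le\omega.$$
Replacing $\rho_{\le j-10}$ by $\bar\rho=\rho_{\le m}$ produces an error $O(\omega)$. By Lemma (3.3), $\bar\rho=O(1)$ and $\partial\bar\rho=O(2^{(1-r)m})$.

Let $V=(b_0-p,\nabla\Phi)$. Then $V-\partial\Phi\in\mathcal C^r$ and $\partial^\alpha V_\alpha=q$. Let $W,W',W''$ be the pieces of $V$ that correspond to $f,f',f''$. Thus
$$W=\partial f+O(2^{-rj}),\qquad \partial^\alpha W_\alpha=O(Z2^{(1-r)j}),$$
and similarly for $W'$ and $W''$ at their own frequencies.

The current $I_\alpha=fW'_\alpha-f'W_\alpha$ is $O(2^{(1-2r)j})$. In its divergence the leading terms $\partial^\alpha f\,\partial_\alpha f'$ cancel, so
$$\partial^\alpha I_\alpha=O\big((1+Z)2^{(1-2r)j}\big).$$
Since $2f\partial f'=I+\partial(ff')+O(2^{-2rj})$, we obtain

$$\begin{aligned}2\bar\rho f\,\partial^\alpha f'\partial_\alpha f''&=\bar\rho\,I^\alpha\partial_\alpha f''+\bar\rho\,\partial^\alpha(ff')\,W''_\alpha+O(\omega')\\&=\partial^\alpha\big(\bar\rho f''I_\alpha+\bar\rho ff'W''_\alpha\big)-f''\,\partial^\alpha(\bar\rho I_\alpha)-ff'\,\partial^\alpha(\bar\rho W''_\alpha)+O(\omega').\end{aligned}$$

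The field under the first divergence is $O(\omega')$, with a constant independent of $Z$. The next term is $O((1+Z)\omega)$. So is the one after it, because $\partial^\alpha(\bar\rho W''_\alpha)=O((1+Z)2^{(2-2r)m})$ and $m\le j+5$.

*Step 3: summation.* Sum over $m>k$ and $j>k_1$. The time components of the fields give $\partial_t$ of a term which is
$$O\big(2^{(1-2r)k_1}2^{-rk}\big).$$
The spatial divergences cost a factor $2^k$ after $P_k$ is applied. Together with the remainders they give
$$O\big(2^{(1-2r)k_1}(1+Z)2^{(1-r)k}\big).$$
Now sum over $k$. All series converge smoothly because $\Phi$ is smooth. We obtain a new pair with
$$\|p_{\rm new}\|_r\le C2^{(1-2r)k_1},\qquad Z_{\rm new}\le C(k_1)+C2^{(1-2r)k_1}Z.$$
Choose $k_1$ so that $C2^{(1-2r)k_1}\le\epsilon$. ∎

**(4.3) Theorem.** *Let $u(t,x,y)$ be a smooth family of solutions with $\|u[t]\|_{C^r}\le R$ on $[0,T]$. Then*
$$[u(t)]_r+[\partial_tu(t)]_{r-1}\le C\big([u(0)]_r+[\partial_tu(0)]_{r-1}\big),\qquad C=C(\Gamma,n,r,N,R,T).$$

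*Proof.* Put $\pi=b_0-p$ and $\mathcal M=[\Phi]_r+[\pi]_{r-1}$. Then
$$\partial_t\Phi=\pi+(p-c_0),\qquad \partial_t\pi=\Delta\Phi+q.$$
By the definition of $\|\cdot\|$, we have $[p-c_0]_r+[q]_{r-1}\le C_\epsilon\mathcal N$ and $\mathcal M(0)\lesssim\mathcal N(0)$. The seminorm $[\,\cdot\,]$ is the $L^2$ norm of a linear operation in $y$, which commutes with this system. The energy inequality for each $P_k$ therefore gives

$$\mathcal M(t)\le C_\epsilon\Big(\mathcal N(0)+\int_0^t\mathcal N\Big). \tag{4.4}$$

The same bound holds for $[u(t)]_{r-1}$, by integrating $\partial_tu$.

To return to $u$, use $\partial_tu=g(\pi+p)$ and $\nabla u=g(\nabla\Phi+\vec c)$. By Lemmas (2.2)(b) and (3.3),
$$\mathcal N\le\eta+C\big(\mathcal M+\epsilon\mathcal N+[u]_{r'}\big),$$
with $C$ independent of $\epsilon$. Splitting into high and low frequencies gives $[u]_{r'}\le\epsilon\mathcal N+C_\epsilon[u]_{r-1}$. Fix $\epsilon$ small and absorb the terms $\epsilon\mathcal N$. By (4.4),
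$$\mathcal N(t)\lesssim\mathcal N(0)+\int_0^t\mathcal N.$$
Apply Gronwall's inequality and let $\eta\to0$. ∎

*Proof of Theorem (1.6).* The first claim is the case $Y=\{0,1\}$. For the second, take $Y=\mathbb T^n$ and the family $u(t,x+y)$. Theorem (4.3) bounds $\|\nabla^Nu[t]\|_{B^r}$ for every $N$. So $u$ stays bounded in $C^1$ and continues. ∎

## 5. Concentration for random data

Fix $r<r_1<\min(s,1)$ and put $\theta=(r_1-r)/n$. Choose $\delta,\sigma\in(0,\frac14)$ so small that

$$\tfrac n2-(1-\delta)\big(s+\tfrac n2-r\big)\le-3\sigma. \tag{5.1}$$

Fix $R$ and $T$. Constants may depend on these parameters and on $\Gamma,\Psi,\Xi,\Xi_0$, but not on $J$ or on the matrices $C_\ell$.

Let $\phi^{(j)}$ be the shell $2^{j-1}\le|\ell|<2^j$ of (1.2), with $\phi^{(0)}$ the constant term. For $\mathbf y=(y_j)_{j\ge0}$, $y_j\in\mathbb T^n$, translate each shell $\phi^{(j)}$ by its own $y_j$. This multiplies the $\xi_\ell$ by phases and so preserves their law. Let $u^{J,\mathbf y}$ be the solution corresponding to the translate of $\phi^{\le J}$.

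**(5.2) Definition.** For $\tau\le T$, let $\mathcal G(J,\tau)$ be the set of $\xi=(\xi_\ell)_{|\ell|<2^J}$ with the following two properties:

1. $\|\phi^{(j)}\|_\infty\le R\,2^{-r_1j}$ for all $j\le J$;
2. for every $\mathbf y$, the solution $u^{J,\mathbf y}$ exists on $[0,\tau]$ and satisfies $\|u^{J,\mathbf y}[t]\|_{C^r}\le R$ there.

The set $\mathcal G(J,\tau)$ is invariant under all the translations $\mathbf y$. We need no lower bound on its probability.

Let $X_k=X_k(t,x)$ denote any one component of $2^{rk}P_ku^J(t,x)$ or of $2^{(r-1)k}P_k\partial_tu^J(t,x)$.

**(5.3) Lemma.** *Let $\xi\in\mathcal G(J,\tau)$ and $t\le\tau$.*

*(a) If also $\tilde\xi\in\mathcal G(\tilde J,\tau)$, then $|X_k-\tilde X_k|\lesssim2^{kn/2}\|\phi^{\le J}-\tilde\phi^{\le\tilde J}\|_{B^r}$.*

*(b) Let $m\ge0$ and $k\ge1$. Translate all shells $j>m$ by the same $y$, and let $\bar X_k$ be the average of $X_k$ over $y\in\mathbb T^n$. Then $|\bar X_k|\le C_N2^{kn/2}2^{N(m-k)}$ for every $N$.*

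*(c) $\|\nabla^Nu^J[t]\|_{B^r}\le C_N2^{NJ}$ for every $N$.*

*Proof.* (a) Apply Lemma (2.2)(a),(b) with $Y=\{0,1\}$ and $\mathcal N=\|\phi^{\le J}-\tilde\phi^{\le\tilde J}\|_{B^r}$. It shows that the data (1.3) differ by at most $C\mathcal N$ in $B^r$. Now use Theorem (1.6) and Bernstein's inequality.

(b) We may assume $m\le J$. Let $u^{(y)}$ be the solution obtained when the shells $j>m$ are evaluated at $x-y$. Put
$$U(t,x,y)=u^{(y)}(t,x+y).$$
This is a smooth family of solutions, bounded by $R$ in $C^r$. Its data are given by (1.3) with $x+y$ in the first argument of $\Psi,\Xi,\Xi_0$, and with the field
$$\phi^{\le m}(x+y)+\sum_{m<j\le J}\phi^{(j)}(x).$$
The high shells do not depend on $y$. Apply Lemma (2.2) with $Y=\mathbb T^n$ and $\mathcal N=2^{Nm}$, and then Theorem (4.3). We obtain
$$[U(t)]_r+[\partial_tU(t)]_{r-1}\lesssim2^{Nm}.$$

Let $\bar u$ be the average of $u^{(y)}$ over $y$. With normalized measure on $\mathbb T^n$,
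$$P_k\bar u(t,x)=\int(P_kU)(t,x-y,y)\,dy=\int(P_kU)(t,z,x-z)\,dz.$$
In the last integral, derivatives in $x$ fall on the parameter. Hence $\|\nabla^NP_k\bar u\|_{L^2}\lesssim2^{-rk}2^{Nm}$. The same holds for $2^{-k}P_k\partial_t\bar u$. Bernstein's inequality gives (b).

(c) This is the estimate for $U$ with $m=J$. ∎

It follows from (a), (c) and the classical theory that $\mathcal G(J,\tau)$ is closed.

**(5.4) Lemma.** *There is $k_*$ such that for all $k\ge k_*$, all $J$, all $t\le T$ and all $x$,*
$$\mathbb P\big(\mathcal G(J,t)\cap\{|X_k(t,x)|>2^{-\sigma k}\}\big)\le\exp(-2^{2\sigma k}).$$

*Proof.* Let $m=\lfloor(1-\delta)k\rfloor$. Lemma (5.3)(b), with $N$ large, gives $|\bar X_k|\lesssim2^{-k}$ on $\mathcal G(J,t)$. If $m\ge J$, then $X_k=\bar X_k$ and we are done.

Otherwise fix the coefficients in the shells $j\le m$. Let $\gamma$ be the Gaussian law of the remaining ones, and let $G$ be the corresponding section of $\mathcal G(J,t)$. If $\gamma(G)\le\exp(-2^{2\sigma k})$, the desired bound holds for this section. So assume the contrary.

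For two points of $G$, (1.2) gives
$$\|\phi^{\le J}-\tilde\phi^{\le J}\|_{B^r}\lesssim2^{-(s+n/2-r)m}\,|\xi-\tilde\xi|,$$
where $|\cdot|$ is the Euclidean norm. By Lemma (5.3)(a) and (5.1), $X_k$ is Lipschitz on $G$ with constant $\lambda=C2^{-3\sigma k}$. This compares the two points directly, so $G$ need not be convex.

Extend $X_k$ from $G$ to a $\lambda$-Lipschitz function $F$ on the whole space, and let $\mu=\int F\,d\gamma$. Gaussian concentration [17] gives

$$\int\exp\big(c\,\lambda^{-2}|F-\mu|^2\big)\,d\gamma\le C. \tag{5.5}$$

By Jensen's inequality,
$$\frac1{\gamma(G)}\int_G|F-\mu|\,d\gamma\lesssim\lambda\sqrt{\log(C/\gamma(G))}\lesssim2^{-2\sigma k}.$$
Both $G$ and $\gamma$ are invariant under a common translation of the high shells. Therefore
$$\Big|\int_GF\,d\gamma\Big|=\Big|\int_G\bar X_k\,d\gamma\Big|\lesssim2^{-k}\gamma(G).$$
The last two estimates give $|\mu|\lesssim2^{-2\sigma k}$. For large $k$, (5.5) then yields
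$$\gamma\big(|F|>2^{-\sigma k}\big)\le C\exp(-c2^{4\sigma k})\le\exp(-2^{2\sigma k}).$$
Integrate over the low coefficients. ∎

**(5.6) Proposition.** *For all large $J$ there is an event $\mathcal B_J$, of probability at most $\exp(-2^{\sigma\theta J})$, outside of which the following holds. Whenever $t\le T$ and $\xi\in\mathcal G(J,t)$,*
$$|X_k(t,x)|\le2\cdot2^{-\sigma\theta J}\qquad\text{for all }k\ge\theta J\text{ and all }x,$$
*for $u^J$ and for every $u^{J,\mathbf y}$.*

*Proof.* For $k\ge2J$ this follows from Lemma (5.3)(b) with $m=J$ and $N$ large.

Let $\theta J\le k\le2J$. On $\mathcal G(J,t)$, and for times up to $t$, the quantity $X_k$ is Lipschitz in time, in $x$ and in $(y_0,\dots,y_J)$, with constant at most $2^{CJ}$. For $\mathbf y$ this follows from Lemma (5.3)(a). For time and $x$ it follows from Lemma (5.3)(c) and the equation.

Choose a grid in these variables, containing the time $0$, of spacing $2^{-C'J}$ with $C'$ large. It has at most $2^{CJ^2}$ points. Let $\mathcal B_J$ be the union of the events in Lemma (5.4), translated by $\mathbf y$, over the grid, over the components, and over $\theta J\le k\le2J$. Translation preserves probability, so
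$$\mathbb P(\mathcal B_J)\le2^{CJ^2}\exp(-2^{2\sigma\theta J})\le\exp(-2^{\sigma\theta J}).$$
If $\xi\in\mathcal G(J,t)$, then $\xi\in\mathcal G(J,t')$ for the last grid time $t'\le t$. The bound at the grid points and the Lipschitz estimate finish the proof. ∎

## 6. The construction of the map

**(6.1) Lemma.** *There is $J_1=J_1(R,T)$ with the following property. Let $J_0\ge J_1$ and $T'\le T$, and suppose that:*

1. *$\|\phi^{(j)}\|_\infty\le R2^{-r_1j}$ for all $j$;*
2. *$\|u^{J,\mathbf y}[0]\|_{C^r}\le R-2$ for all $J$ and $\mathbf y$;*
3. *every $u^{J_0,\mathbf y}$ exists on $[0,T']$, with $C^r$ norm at most $R-2$;*
4. *no event $\mathcal B_J$ with $J\ge J_0$ occurs.*

*Then every $u^{J,\mathbf y}$ with $J>J_0$ exists on $[0,T']$, and*

$$\|u^{J,\mathbf y}[t]-u^{J-1,\mathbf y}[t]\|_{C^r}\le C\,2^{-\sigma\theta J}. \tag{6.2}$$

*Proof.* We use induction on $J$. Choose $J_1$ so that the right sides of (6.2) sum to at most $1$ over $J>J_1$. The induction hypothesis then gives $\xi\in\mathcal G(J-1,T')$.

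Let $\tau^*$ be the supremum of the times $\tau\le T'$ with $\xi\in\mathcal G(J,\tau)$. By Theorem (1.6), all the solutions $u^{J,\mathbf y}$ extend to $\tau^*$, and $\xi\in\mathcal G(J,\tau^*)$.

Let $t\le\tau^*$. For $k\ge\theta J$, Proposition (5.6) bounds $X_k$ by $C2^{-\sigma\theta J}$ at both levels $J$ and $J-1$. For $k<\theta J$, Lemma (5.3)(a) bounds the difference between the two levels by
$$C2^{kn/2}\|\phi^{(J)}\|_{B^r}\lesssim2^{n\theta J/2}\,2^{(r-r_1)J}=2^{-n\theta J/2}\le2^{-\sigma\theta J}.$$
Thus (6.2) holds on $[0,\tau^*]$, and $\|u^{J,\mathbf y}[t]\|_{C^r}\le R-1$ there.

The parameters $(y_0,\dots,y_J)$ range over a compact set. If $\tau^*<T'$, the classical theory would extend all the solutions a little further with norm at most $R$. Hence $\tau^*=T'$. ∎

*Proof of Theorem (1.4).* Each value of $\phi^{(j)}$ is Gaussian with variance $\lesssim2^{-2sj}$. The supremum of $\phi^{(j)}$ is controlled by its values on a grid of $C2^{nj}$ points. Hence

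$$\mathbb P\big(\|\phi^{(j)}\|_\infty>A2^{-r_1j}\big)\le C2^{nj}\exp\big(-cA^22^{2(s-r_1)j}\big). \tag{6.3}$$

(i) Take $T=1$ in Section 5. By (6.3) and Lemma (2.2), almost surely hypothesis 1 of Lemma (6.1) holds for some integer $R$, and hypothesis 2 holds with $R-3$ in place of $R-2$. By the Borel–Cantelli lemma, almost surely only finitely many $\mathcal B_J$ occur for each integer $R$. Choose $J_0\ge J_1$ beyond them. The data of $u^{J_0,\mathbf y}$ form a compact family of smooth functions, so hypothesis 3 holds for some $T'>0$. By (6.2), $u^J$ converges in $C^r$ on $[0,T']$.

(ii) The field $\varepsilon\phi$ has the form (1.2), so all constants are uniform in $\varepsilon\le1$. Let $R=3+\sup_t\|\bar u[t]\|_{C^r}$. By (6.3), outside an event of probability at most $\exp(-\varepsilon^{-c})$,
$$\|\varepsilon\phi^{(j)}\|_\infty\le\varepsilon^{1/2}2^{-r_1j}\qquad\text{for all }j.$$
This gives hypotheses 1 and 2.

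Let $N=n+3$, and choose $J_0$ with $2^{NJ_0}\sim\varepsilon^{-1/4}$. Every translate of $\varepsilon\phi^{\le J_0}$ has $H^N$ norm at most $C\varepsilon^{1/4}$. By classical stability, $u^{J_0,\mathbf y}$ exists on $[0,T]$ and lies within $C\varepsilon^{1/4}$ of $\bar u$ in $C^r$. This gives hypothesis 3.

The events $\mathcal B_J$ with $J\ge J_0$ have total probability at most $C\exp(-2^{\sigma\theta J_0})$. Sum (6.2) over $J>J_0$ and decrease $c$.

(iii) Apply Theorem (1.6) to $u^J$ and a member of the given sequence, and pass to the limit. ∎

*Proof of Corollary (1.5).* We use the conformal method of Christodoulou [9]. The future of $\mathcal H$ is the region $|X|<X_0\le1$. This is the domain of dependence of the unit disc, for evolution in $\tau=1-X_0\in[0,1]$. In these variables $\Omega=X_0^2-|X|^2$ and $\partial^\alpha\Omega\,\partial_\alpha\Omega=4\Omega$.

Let $\Gamma$ be the Christoffel symbols of the chart, cut off away from the origin. The Kelvin transform turns (1.1) into
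$$\Box\tilde u+\Omega^{\beta-1}\Big\{\Omega\,\Gamma(\partial^\alpha\tilde u,\partial_\alpha\tilde u)+2\beta\,\partial^\alpha\Omega\;\Gamma(\tilde u,\partial_\alpha\tilde u)+4\beta^2\,\Gamma(\tilde u,\tilde u)\Big\}=0,$$
with $\Gamma$ evaluated at $\Omega^\beta\tilde u$. The coefficients are smooth because $\beta$ is a positive integer. Cut them off outside $|X|\le2$, keeping them unchanged for $|X|\le1$, and regard $X$ as a point of $\mathbb T^n$.

Now adjoin to the unknown the free waves $\tau$, $\cos(X_i+\tau)$ and $\sin(X_i+\tau)$, for $1\le i\le n$. The coefficients are smooth functions of the enlarged unknown. Moreover, the constant $1$ and each derivative $\partial_\alpha\tilde u$ are combinations of Minkowski products of its gradients, with smooth coefficients. For instance,
$$1=\partial^\alpha\tau\,\partial_\alpha\tau,\qquad \partial_\tau\tilde u=\partial^\alpha\tau\,\partial_\alpha\tilde u,\qquad (\partial_\tau-\partial_i)\tilde u=\partial^\alpha(X_i+\tau)\,\partial_\alpha\tilde u.$$
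So the enlarged system has the form (1.1), and its data have the form (1.3). For $\phi=0$ it has the smooth solution $\tilde u=0$.

Theorem (1.4)(ii) with $T=1$ gives convergence and the bound $|\tilde u|\le C\varepsilon^c$. Since $\Omega\le1$ in the future of $\mathcal H$, the maps $\Omega^\beta\tilde u^J$ stay in the region where $\Gamma$ was not modified. They are therefore wave maps, and the stated decay follows. ∎
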